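\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\proj{\mathbb{P}}\def\Oh{\mathcal{O}}
\def\cB{\mathcal{B}}\def\cE{\mathcal{E}}\def\cJ{\mathcal{J}}\def\cL{\mathcal{L}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tub}{tub}
\DeclareMathOperator{\fp}{fp}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{\bf Computing Volumes of Semialgebraic Sets\\
to High Precision in Singly Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\small {\bf Abstract.}
The volume of a fixed compact semialgebraic set is known to be computable
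to $p$ bits in time almost linear in $p$. We bound the dependence of the
cost on the set. For any set of finite volume in $\R^n$, defined by $s$
polynomials of degree $d$ and bit size $\tau$, a deterministic algorithm
needs $\tau^{\Oh(1)}(sd)^{\Oh(n)}\,p\log^3p$ bit operations. The same bound
holds for absolutely convergent integrals of rational functions. The
algorithm follows a linear homotopy, and the main step in its analysis
bounds the precision it needs by the number of steps it takes.}
\end{quote}

\section{Introduction}

A semialgebraic set is a subset of $\R^n$ described by a Boolean combination
of polynomial equations and inequalities. If the description involves $s$
polynomials of degree at most $d$, then $(sd)^{\Oh(n)}$ operations suffice to
decide whether the set is empty~\cite{BPR}. Can its volume be computed at the
same price? Volumes need not be algebraic numbers, so one asks for $p$ correct
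bits at a cost polynomial in $p$.

Most methods have a cost exponential in $p$. This is so for
sampling~\cite{Koiran}, for random walks in convex bodies~\cite{DFK}, and, as
far as has been proved, for moment relaxations~\cite{HLS}. The exception, and
the work closest to ours, is due to Lairez, Mezzarobba and Safey
El~Din~\cite{LMS}. They slice a compact set one coordinate at a time, compute
the differential equations satisfied by the volumes of the slices, and solve
these numerically. For a fixed set their cost is almost linear in $p$.
Assuming a conjecture of Dimca, they also give a singly exponential bound for
the number of arithmetic operations in the algebraic subroutines. They give no
bound in terms of $n$ and $d$ for the bit cost of the numerical part. The
algorithms of Sert\"oz~\cite{Sertoz} and of Lairez, Pichon-Pharabod and
Vanhove~\cite{LPV} for periods of complex hypersurfaces rest on the same kind
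of numerical continuation.

The difficulty is one of precision. The coefficients of the differential
equations have exponentially many bits, and their poles may be doubly
exponentially close to each other. Gr\"onwall's inequality then allows errors
to grow by a triply exponential factor, and absorbing such a factor would take
doubly exponentially many bits.

Briquel, Cucker, Pe\~na and Roshchina~\cite{BCPR} met a similar difficulty in
their finite-precision analysis of a homotopy for Smale's 17th problem. They
did not estimate the largest condition number along the path directly. They
observed that an adaptive step changes the condition number by a bounded
factor, so that the number of steps bounds the number of bits. We apply this
idea to a homotopy that carries integrals instead of zeros. The quantity which
changes by a controlled factor at each step is now the Hodge norm of a cycle.

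Our input is a quantifier-free formula in $s\geq1$ polynomials of
$\Z[x_1,\ldots,x_n]$ of degree at most $d$, with $d\geq2$, together with an
integer $p\geq2$. We let $\tau$ bound both the bit size of the coefficients and
the number of atoms and connectives in the formula. Cost is the number of bit
operations.
\medskip

\noindent{\bf Theorem~A.}\quad{\em
There is a deterministic algorithm which, given such a formula defining a set
$S\subseteq\R^n$ of finite volume, returns a rational number within $2^{-p}$ of
$\vol S$ at cost
$$
  \tau^{\Oh(1)}\,(sd)^{\Oh(n)}\;p\log^3p .
$$}

The set may be singular and unbounded, and no conjecture is assumed. To our
knowledge, no bound on the bit cost that is singly exponential in $n$ and
polynomial in $p$ was known, even for a compact set with smooth boundary.

The second result covers the real periods of Kontsevich and Zagier~\cite{KZ}.
\medskip

\noindent{\bf Theorem~B.}\quad{\em
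Let $S\subseteq\R^n$ be given by a formula as above, and let $A$ and $B\neq0$ be
integer polynomials of degree at most $d$ and bit size at most $\tau$. If
$\int_S(A/B)\,dx$ converges absolutely, then it can be computed within $2^{-p}$
at cost $\tau^{\Oh(1)}(sd)^{\Oh(n)}\,p\log^3p$.}
\medskip

We add three remarks.

{\bf (1)} Under the Exponential Time Hypothesis the exponent $\Oh(n)$ cannot be
replaced by $o(n)$. Given a graph on $\{1,\ldots,m\}$, take the union of the
open unit cubes in $\R^n$ indexed by its ordered $n$-cliques. It is defined by
a formula of length $\Oh(n^2m^2)$ in the $n(m+1)$ polynomials $x_i-j$, and its
volume counts these cliques. The hypothesis excludes detecting an $n$-clique in
time $f(n)m^{o(n)}$, for any function $f$~\cite{CHKX}.

{\bf (2)} The algorithm does not check that the volume is finite. The constants
in the exponents are universal and effective, but they are large, and we make
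no claim of practicality.

{\bf (3)} Several ingredients are borrowed. Computing volumes through
differential equations is the approach of~\cite{LMS}, and starting at a Fermat
hypersurface is that of~\cite{Sertoz}. The reduction in \S\ref{sec:ode} is of
the Griffiths--Dwork kind~\cite{Griffiths}. Fast summation of series solutions
comes from~\cite{CC,vdH}, and linear algebra on signs of products
from~\cite{BKR}. Deligne~\cite{Deligne} used the curvature estimate of
\S\ref{sec:hodge} to bound monodromy.

\section{Preliminaries}

\subsection{Setting and Notation}

Until Section~\ref{sec:A}, $n\geq3$ is odd and $D\geq4$ is even. We write
$\partial_i=\partial/\partial x_i$, $\Theta=\sum_ix_i\partial_i$, and
$$
 E:=1+x_1^D+\cdots+x_n^D,\qquad \cB:=\{0,\ldots,D-2\}^n,\qquad \mu:=(D-1)^n .
$$

\begin{definition}
A {\em family} is a polynomial $F=E+H$ with $H\in\Z[t,x]$, $\deg_xH<D$ and
$H(0,x)=0$. Its {\em size} $N$ is the maximum of $D^n$, $\deg_tH$, and the bit
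size of the coefficients. We put $F_t:=F(t,\cdot)$.
\end{definition}

A number, polynomial or matrix over $\Q(i)$ is {\em small} if its dense encoding
has length $N^{\Oh(1)}$. There are $N^{\Oh(1)}$ monomials in $x$ of degree at
most $3nD$.

Let $V_t\subset\C^n$ be the zero set of $F_t$, let $Q_t(x_0,\ldots,x_n)$ be the
homogenization of $F_t$, and let $W_t\subset\proj^n$ be its zero set. The section
$W^\infty$ of $W_t$ by $x_0=0$ is a Fermat hypersurface independent of $t$.
Along $W^\infty$ the variety $W_t$ is smooth and transversal to this hyperplane.
We call $t\in\C$ {\em regular} if $F_t$ and $\nabla F_t$ have no common zero in
$\C^n$. For instance, $0$ is regular. By Ehresmann's theorem the pairs
$(W_t,W^\infty)$ form a locally trivial fibration over the regular points. Hence
homology classes of $V_t$ can be transported along paths of regular points.

\subsection{Periods and their Differential Equation}\label{sec:ode}

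For $f,g\in\Q[t,x,1/F]$ we write $f\equiv g$ if $f-g=\sum_i\partial_if_i$ with
all $f_i$ in the same ring. Every polynomial is $\equiv0$.

\begin{proposition}\label{prop:ode}
Given a family $F$, one can compute at cost $N^{\Oh(1)}$ a polynomial
$\chi\in\Z[t]$, polynomials $a_0,\ldots,a_n\in\Z[t,x]$ of degree at most $nD$
in $x$, a matrix $M\in\Z[t]^{\cB\times\cB}$ and a vector $r\in\Q[t]^{\cB}$ such
that:
\begin{enumerate}
\item[(i)] $\chi=a_0F+\sum_{i\geq1}a_i\partial_iF$, and $\chi(t)\neq0$ if and
only if $t$ is regular;
\item[(ii)] $\chi\,\partial_t(x^\alpha/F)\equiv
\sum_{\beta\in\cB}M_{\alpha\beta}\,x^\beta/F$ for all $\alpha\in\cB$;
\item[(iii)] $\Theta F/F\equiv n\sum_{\alpha\in\cB}r_\alpha\,x^\alpha/F$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\beta\notin\cB$, write $x^\beta=hx_i^{D-1}$ with $h$ a monomial of degree
$e$. Then
\begin{equation}\label{eq:div}
  Dx^\beta=h\,\partial_iF-h\,\partial_iH,
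\end{equation}
and the last term has degree less than $|\beta|$. Iterating this rule divides a
polynomial by the $\partial_iF$ and leaves a remainder supported on $\cB$. For
each $t$ the $\partial_iF_t$ have pairwise coprime leading monomials. So they
form a Gr\"obner basis, and the $x^\alpha$ with $\alpha\in\cB$ are a basis of
$\C[x]/(\nabla F_t)$. Let $C(t)$ be the matrix of multiplication by $F_t$ in this
basis. Its eigenvalues are the critical values of $F_t$. We take $\chi=\det C$,
obtain $a_0$ by applying the adjugate of $C$ to $1$, and obtain the other $a_i$
by dividing $a_0F$. This gives (i), for now over $\Q$.

For any polynomial $g$ we have
$$
 \frac{\partial_jg\,\partial_iF-\partial_ig\,\partial_jF}{F}
 =\partial_j\Big(\frac{g\,\partial_iF}{F}\Big)
 -\partial_i\Big(\frac{g\,\partial_jF}{F}\Big)\equiv0 .
$$
Taking $g=x_jh$ and summing over $j$ yields
$(n+e-1)\,h\,\partial_iF/F\equiv\partial_ih\;\Theta F/F$. The polynomial
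$R:=\Theta F-DF$ has degree less than $D$, and with~\eqref{eq:div} we get
\begin{equation}\label{eq:red}
 \frac{Dx^\beta}{F}\equiv
 \frac1F\Big(\frac{R\,\partial_ih}{n+e-1}-h\,\partial_iH\Big).
\end{equation}
The numerator on the right has degree less than $|\beta|$. Thus
iterating~\eqref{eq:red} reduces any $A/F$ to a combination of the $x^\alpha/F$
with $\alpha\in\cB$. The case $A=R$ gives (iii).

For (ii) put $g=-x^\alpha\partial_tF$. By (i),
$$
 \chi\,\partial_t\Big(\frac{x^\alpha}F\Big)=\frac{\chi g}{F^2}
 \equiv\frac{ga_0+\sum_i\partial_i(ga_i)}{F},
$$
and we reduce the right-hand side, whose numerator has degree at most $3nD$.

On polynomials of degree at most $3nD$, each of the two rules is a small matrix
over $\Q[t]$, and it is applied at most $3nD$ times. The remaining work is a
determinant and an adjugate over $\Q[t]$. The cost is therefore $N^{\Oh(1)}$.
Finally we multiply $\chi$, the $a_i$ and $M$ by a common denominator.
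\end{proof}

For $\gamma\in H_{n-1}(V_t;\Z)$ let $\tub\gamma\in H_n(\C^n\setminus V_t;\Z)$
be the Leray tube around $\gamma$. The {\em period vector} of $\gamma$ has the
coordinates
$$
 \int_\gamma\frac{x^\alpha dx}{dF_t}
 =\frac1{2\pi i}\int_{\tub\gamma}\frac{x^\alpha dx}{F_t},\qquad\alpha\in\cB .
$$
The tube can be kept fixed when $t$ moves slightly, and exact forms integrate
to zero on it. So the period vector of a transported class solves
\begin{equation}\label{eq:GM}
  \chi(t)\,y'=M(t)\,y .
\end{equation}
If $t$ is real and regular, then $V_t\cap\R^n$ is a compact cycle, oriented as
the boundary of $\{F_t<0\}\subset\R^n$. Its period vector $w(t)$ has the
coordinates
$$
 w_\alpha(t)=\int_{V_t\cap\R^n}\frac{x^\alpha\,d\sigma}{|\nabla F_t|},
$$
where $d\sigma$ is surface measure. It solves~\eqref{eq:GM} on every interval of
regular points. The divergence theorem for the field $x$, together with
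Proposition~\ref{prop:ode}(iii), gives
\begin{equation}\label{eq:vol}
  \vol\{F_t<0\}=\sum_{\alpha\in\cB}r_\alpha(t)\,w_\alpha(t).
\end{equation}

\subsection{Condition Numbers and Hodge Norms}\label{sec:hodge}

Let $Y$ be the matrix solution of~\eqref{eq:GM} with $Y(0)=\mathrm{Id}$,
continued along a given path. The amplification of errors is measured by the
{\em condition number}
$$
  \kappa(t):=\max\{\|Y(t)\|,\|Y(t)^{-1}\|\}.
$$
Let $Z$ be the zero set of $(t+1)\chi(t)$ and let $\rho(t)$ be the distance from
$t$ to $Z$. The extra point $-1$ only serves to bound $\rho$ from above.

A class $\gamma\in H_{n-1}(V_t;\Z)$ defines by Poincar\'e duality a primitive
class in $H^{n-1}(W_t;\C)$, and these classes span the primitive cohomology. We
denote by $\|\gamma\|_t$ the $L^2$ norm of the harmonic representative for the
Fubini--Study metric. This is the Hodge norm of the polarized variation of Hodge
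structure formed by the primitive cohomology, whose rank is at most $D^n$. A
primitive class $\eta$ of pure Hodge type satisfies
$\|\eta\|_t^2=|\eta\cdot\bar\eta|$. See~\cite{Voisin} for these facts.

We use the following estimate, which goes back to~\cite{Schmid,Simpson}. The
explicit constant is that of the ``basic estimate'' in~\cite{SS}.

\begin{theorem}\label{thm:basic}
The Higgs field $\theta$ of a polarized variation of Hodge structure of rank $k$
on the punctured unit disc satisfies, in the Hodge norm,
$$
 \|\theta(\partial/\partial t)\|\leq
 \frac12\binom{k+1}3^{1/2}\frac1{|t|\,\big|\log|t|\big|}.
$$
\end{theorem}

Given $t\notin Z$, apply this on a punctured disc of radius $\rho(t)/2$ whose
center is at distance $\rho(t)/4$ from $t$. It gives
$\|\theta(\partial/\partial t)\|=\Oh(N^{3/2}/\rho(t))$. The flat connection is
the sum of $\theta$, its adjoint, and a connection preserving the Hodge norm.
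Hence every transported class satisfies, for a universal constant $c$,
\begin{equation}\label{eq:schwarz}
  \big|\,d\|\gamma\|_t\,\big|\leq cN^{3/2}\,\|\gamma\|_t\,\frac{|dt|}{\rho(t)} .
\end{equation}

We also need the homology of $V_0$. Let $\zeta=e^{2\pi i/D}$, let $u_j$ multiply
$x_j$ by $\zeta$, and let $U\simeq(\Z/D)^n$ be the group these maps generate. Put
$$
 \Delta:=e^{\pi i/D}\,\{x\in\R_{\geq0}^n\mid x_1^D+\cdots+x_n^D=1\}\subset V_0,
 \qquad \delta:=(1-u_1)\cdots(1-u_n)\Delta .
$$

\begin{theorem}[Pham~\cite{Pham}; see also~\cite{Looijenga}]\label{thm:pham}
The chain $\delta$ is a cycle, and the classes $u^\beta\delta$ with
$\beta\in\cB$ form a basis of $H_{n-1}(V_0;\Z)$. For every $u\in U$ the
intersection number $u\delta\cdot\delta$ has absolute value at most $2$.
\end{theorem}

For $\alpha\in\cB$ we put
$$
 e_\alpha:=\frac{|\alpha|+n}{D},\qquad
 \Gamma_\alpha:=D^{-n}\prod_{j=1}^n\Gamma\Big(\frac{\alpha_j+1}D\Big).
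$$
By Dirichlet's integral, the image of the measure $x^\alpha dx$ on
$\R^n_{\geq0}$ under $x\mapsto\sum_jx_j^D$ is
\begin{equation}\label{eq:dirichlet}
  \frac{\Gamma_\alpha}{\Gamma(e_\alpha)}\,v^{e_\alpha-1}\,dv .
\end{equation}

\subsection{A Linear Homotopy}

Define $y^0\in\R^{\cB}$ by $y^0_\alpha:=2^n\Gamma_\alpha\Gamma(1-e_\alpha)$ if all
the $\alpha_j$ are even, and $y^0_\alpha:=0$ otherwise. In the first case
$|\alpha|+n$ is odd, so $e_\alpha$ is not an integer. The pair $(E,y^0)$ is the
initial pair of our homotopy. The next result shows that it leads to the periods
of the real cycle, with no need to know the topology of that cycle.

\begin{proposition}\label{prop:hom}
Let $G\in\Z[x]$ with $\deg(G-E)<D$, and assume that $1$ is regular for the family
$F=(1-t)E+tG$. Continue the solution of~\eqref{eq:GM} with $y(0)=y^0$ along a
path of regular points from $0$ to $1$ which lies, except for its ends, in the
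open upper half-plane. Then $w(1)=\frac1\pi\Im y(1)$.
\end{proposition}

\begin{proof}
Since $E>0$ on $\R^n$, the polynomial $F_t$ has no real zero when $t$ is not real
or is close to $0$. For such $t$ let $f=A/F_t^k$ with $A$ a polynomial. At
infinity in $\R^n$,
$$
  f=\sum_{j\geq-n}f_j+\Oh(|x|^{-n-1}),
$$
where the sum is finite and $f_j$ is a homogeneous rational function of degree
$j$ whose denominator is a power of $E-1$. Let
$\cE_\lambda:=\{x\in\R^n\mid\sum_jx_j^D\leq\lambda^D\}$. For $j>-n$ the integral
of $f_j$ on $\cE_\lambda$ is a multiple of $\lambda^{j+n}$. As $n$ is odd,
$f_{-n}$ is an odd function, and its integral on $\cE_\lambda\setminus\cE_1$
vanishes. Thus $\int_{\cE_\lambda}f$ is a polynomial in $\lambda$ plus $o(1)$.
The constant term of this polynomial is Hadamard's finite part
$$
 \fp f=\int_{\cE_1}\Big(f-\sum_{j>-n}f_j\Big)
 +\int_{\R^n\setminus\cE_1}\Big(f-\sum_{j\geq-n}f_j\Big).
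$$
The expansion is holomorphic and locally uniform in $t$, so $\fp$ commutes with
$\partial_t$.

Moreover $\fp\partial_if=0$. Indeed, $\int_{\cE_\lambda}\partial_if$ is a flux
through the boundary of $\cE_\lambda$, to which $f_j$ contributes a multiple of
$\lambda^{j+n-1}$. The contribution of $f_{1-n}$ is zero, because this function is
even and the normal vector is odd. By Proposition~\ref{prop:ode}(ii), the
functions $y_\alpha(t):=\fp(x^\alpha/F_t)$ therefore solve~\eqref{eq:GM}.

If some $\alpha_j$ is odd then $y_\alpha(0)=0$. Otherwise,
by~\eqref{eq:dirichlet}, $y_\alpha(0)$ is $2^n\Gamma_\alpha/\Gamma(e_\alpha)$ times
the finite part of $\int_0^\infty v^{e-1}dv/(1+v)$ at $e=e_\alpha$. This finite
part is $\pi/\sin(\pi e)$ for $0<e<1$, and it changes sign when $e$ increases by
$1$. The reflection formula now gives $y(0)=y^0$.

It remains to let $t=1+i\eta$ with $\eta\downarrow0$. Take a real smooth function
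$\psi$ with compact support, equal to $1$ near the real zeros of $G$, and such that
$G/E$ has no critical point on its support. The finite part of
$(1-\psi)x^\alpha/F_t$ tends to a real number. The remaining part is
$$
 \frac1t\int_{\R^n}\frac{\psi\,x^\alpha/E}{G/E-i\eta/t}\,dx .
$$
The image of $\psi x^\alpha dx/E$ under $G/E$ has a smooth real density with
compact support, whose value at $0$ is $w_\alpha(1)$. Also $i\eta/t$ tends to $0$
in the upper half-plane. By the Sokhotski--Plemelj formula the imaginary part
tends to $\pi w_\alpha(1)$.
\end{proof}

\subsection{Roadmap}

Section~\ref{sec:err} bounds the number of steps along a path, and bounds the cost
of following the path when the growth of the solutions is known.
Section~\ref{sec:hom} bounds this growth by the number of steps. Together they let
us evaluate~\eqref{eq:vol}. Section~\ref{sec:A} writes the volume of an arbitrary
set as a limit of combinations of such volumes, and computes the limit by an
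exact formula. Theorem~B is deduced in Section~\ref{sec:B}.

\section{Error Bounds}\label{sec:err}

\subsection{Basic facts}\label{sec:facts}

Integers with $b$ bits can be multiplied at cost $\Oh(b\log b)$~\cite{HvdH}. For a
small polynomial in $\Z[t]\setminus\{0\}$, the moduli of the nonzero roots and the
distances between distinct roots lie between $2^{-N^{\Oh(1)}}$ and
$2^{N^{\Oh(1)}}$~\cite[Ch.~10]{BPR}. Its roots can be approximated to $N^{\Oh(1)}$
bits at cost $N^{\Oh(1)}$~\cite{Pan}.

The number $\pi$ and the vector $y^0$ can be computed within $2^{-p}$ at cost
$N^{\Oh(1)}p\log^3p$. For $y^0$ one uses the functional equation of $\Gamma$ and,
for $0<a<1$ with denominator $D$ and an integer $X=\Oh(p)$, the formula
$$
 \Gamma(a)=X^ae^{-X}\sum_{k\geq0}\frac{X^k}{a(a+1)\cdots(a+k)}+\Oh(e^{-X}).
$$
Of this series $\Oh(p)$ terms are needed, and they are summed by binary
splitting~\cite[Ch.~4]{BZ}.

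\subsection{Bounding the error along a path}

Consider a system $q(t)y'=A(t)y$, with $q$ and the entries of $A$ in $\Z[t]$, and
points $t_0,\ldots,t_K\in\Q(i)$. Assume that $q$ has no zero in the discs
$B_j:=\{|t-t_j|\leq2|t_{j+1}-t_j|\}$. The {\em local solution} $Y_j$ is the matrix
solution on $B_j$ with $Y_j(t_j)=\mathrm{Id}$. Continuation along the polygon
$t_0,\ldots,t_K$ is multiplication by the {\em transition matrix}
$Y_{K-1}(t_K)\cdots Y_0(t_1)$.

\begin{proposition}\label{prop:cont}
Let $\Lambda$ be a given integer such that $q$, $A$ and the list of the $t_j$ have
dense encodings of length at most $\Lambda$, and $\|Y_j\|\leq2^\Lambda$ on $B_j$ for
all $j$. Then the transition matrix can be computed within $2^{-p}$ at cost
$\Lambda^{\Oh(1)}p\log^3p$.
\end{proposition}

\begin{proof}
There are $K\leq\Lambda$ factors, each of norm at most $2^\Lambda$. Suppose that
each factor is known within $\varepsilon\leq1$ and that each partial product is
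rounded within $\varepsilon$. Then the final error is at most
$2K\varepsilon2^{(\Lambda+1)K}$. So $\log_2(1/\varepsilon)=p+\Oh(\Lambda^2)$ is
enough.

To compute a factor, substitute $t=t_j+(t_{j+1}-t_j)z$ and clear denominators. This
gives $(\sum_lq_lz^l)\,dY_j/dz=(\sum_lA_lz^l)Y_j$ over $\Z[i]$, with $q_0\neq0$.
Write $Y_j=\sum_kC_kz^k$. Cauchy's inequality on $|z|=2$ gives
$\|C_k\|\leq2^{\Lambda-k}$, so it suffices to add $L=p+\Oh(\Lambda^2)$ terms at
$z=1$. The coefficients satisfy
$$
 (k+1)q_0C_{k+1}=\sum_{l\geq0}A_lC_{k-l}-\sum_{l\geq1}(k+1-l)q_lC_{k+1-l}.
$$
Stack the partial sum and the last $\Lambda+1$ coefficients in a column. Passing
from $k$ to $k+1$ multiplies this column by a matrix over $\Z[i]$ and divides it by
$(k+1)q_0$. The matrix has order $\Lambda^{\Oh(1)}$ and entries of
$\Lambda^{\Oh(1)}+\log L$ bits. We multiply the $L$ matrices, and the $L$
denominators, exactly along a balanced binary tree. Each of its $\Oh(\log L)$ levels
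costs $\Lambda^{\Oh(1)}L\log^2L$. One rounded division per entry ends the
computation.
\end{proof}

\subsection{Bounding the number of steps}

We return to a family $F$ and adapt the step length to $\rho$.

\begin{definition}
A sequence $t_0,\ldots,t_K$ of complex numbers is {\em admissible} if $t_0=0$ and
$|t_{j+1}-t_j|\leq\rho(t_j)/4$ for all $j<K$.
\end{definition}

\begin{lemma}\label{lem:steps}
Let $T$ be a small positive integer with $\chi(T)\neq0$. At cost $N^{\Oh(1)}$ one can
compute an admissible sequence of $N^{\Oh(1)}$ small numbers which ends at $T$ and
whose intermediate points lie in the open upper half-plane.
\end{lemma}

\begin{proof}
Take $\varepsilon=2^{-N^{\Oh(1)}}$ such that distinct points of $Z\cup\{0,T\}$ are at
least $8\varepsilon$ apart. Since $Z$ is stable under conjugation, each $z\in Z$ is
real or has $|\Im z|\geq4\varepsilon$. Compute a small rational $b_z$ with
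$|b_z-\Re z|\leq\varepsilon$. For real $v$ we have
$$
 |v+i\varepsilon-z|\geq\max\{\varepsilon,|v-b_z|-\varepsilon\}
 \geq\tfrac13(\varepsilon+|v-b_z|).
$$
List in increasing order $0$, $T$, and those of the numbers
$b_z\pm\varepsilon((13/12)^k-1)$, for $z\in Z$ and $k\geq0$, that lie in $[0,T]$.
There are $N^{\Oh(1)}$ of them. Consecutive members $v<v'$ satisfy
$v'-v\leq(\varepsilon+|v-b_z|)/12$ for every $z$, and so
$v'-v\leq\rho(v+i\varepsilon)/4$. The required sequence consists of $0$, the points
$v+i\varepsilon$, and $T$. Its first and last steps have length $\varepsilon$ and
start where $\rho\geq7\varepsilon$.
\end{proof}

\section{Analysis of the Homotopy}\label{sec:hom}

The following result is the counterpart, for periods, of the bound in~\cite{BCPR}
for the largest condition number along a path.

\begin{theorem}\label{thm:main}
Let $F$ be a family of size $N$, let $t_0,\ldots,t_K$ be admissible, and let
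$|t_*-t_K|\leq\rho(t_K)/2$. If $Y$ is continued along the polygon
$t_0,\ldots,t_K,t_*$, then
$$
  \log\kappa(t_*)\leq N^{\Oh(1)}(K+1).
$$
\end{theorem}

The local solutions of~\eqref{eq:GM} are $Y_j(t)=Y(t)Y(t_j)^{-1}$. So the theorem and
Proposition~\ref{prop:cont} have the following consequence.

\begin{corollary}\label{cor:main}
Along an admissible sequence of $N^{\Oh(1)}$ small numbers, the local solutions
of~\eqref{eq:GM} are bounded by $2^{N^{\Oh(1)}}$ on the discs $B_j$. The transition
matrix can be computed within $2^{-p}$ at cost $N^{\Oh(1)}p\log^3p$.\qed
\end{corollary}

\subsection{Bounding the periods}

Let $\cL$ be the polygon in Theorem~\ref{thm:main}. We call a quantity {\em moderate}
if its modulus or norm is at most $2^{N^{\Oh(1)}(K+1)}$, with universal constants.
Sums and products of $N^{\Oh(1)}$ moderate quantities are moderate. By induction,
$$
 (3/4)^j\rho(0)\leq\rho(t_j)\leq|t_j+1|\leq(5/4)^j .
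$$
Also $\rho(0)\geq2^{-N^{\Oh(1)}}$ and $|\chi(t)|\geq\min\{1,\rho(t)\}^{\deg\chi}$.
Hence the length of $\cL$ is moderate, and so are $t$, $1/\rho(t)$ and $1/\chi(t)$
for $t\in\cL$.

Transport the basis of Theorem~\ref{thm:pham} along $\cL$, and let $P(t)$ be the
matrix whose columns are the period vectors of these classes.

\begin{lemma}\label{lem:start}
The matrix $P(0)$ is invertible and $\|P(0)^{\pm1}\|\leq2^{N^{\Oh(1)}}$. In
particular, $Y(t)=P(t)P(0)^{-1}$.
\end{lemma}

\begin{proof}
By~\eqref{eq:dirichlet}, and up to a factor of modulus one which depends only on
$\alpha$, the entry $(\alpha,\beta)$ of $P(0)$ is
$$
 \frac{\Gamma_\alpha}{\Gamma(e_\alpha)}
 \prod_{j=1}^n(1-\zeta^{\alpha_j+1})\,\zeta^{\beta_j(\alpha_j+1)} .
$$
Thus $P(0)$ is a diagonal matrix times the $n$th Kronecker power of the Vandermonde
matrix of $\zeta,\ldots,\zeta^{D-1}$. Distinct $D$th roots of unity are at least $1/D$
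apart, and the arguments of $\Gamma$ lie in $[1/D,n]$. The bounds follow from Cramer's
rule.
\end{proof}

\begin{lemma}\label{lem:hodge}
For each class $\gamma$ of the transported basis and each $t\in\cL$, the norm
$\|\gamma\|_t$ is moderate.
\end{lemma}

\begin{proof}
The group $U$ acts on $W_0$ by holomorphic isometries. The primitive cohomology is
spanned by the orbit of $\delta$, so each character $\lambda$ of $U$ occurs in it at
most once. The eigenspaces are therefore of pure Hodge type, and they are mutually
orthogonal. The component $\delta_\lambda$ of $\delta$ is the average of the classes
$\overline{\lambda(u)}\,u\delta$. By Theorem~\ref{thm:pham},
$$
 \|\delta_\lambda\|_0^2=|\delta_\lambda\cdot\overline{\delta_\lambda}|
 =|\delta_\lambda\cdot\delta|\leq2 .
$$
Hence $\|\gamma\|_0^2\leq2D^n$. Each of the $K+1$ sides of $\cL$ contributes at most
$1$ to $\int|dt|/\rho(t)$. By~\eqref{eq:schwarz} it multiplies $\|\gamma\|_t$ by at
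most $\exp(cN^{3/2})$.
\end{proof}

To pass from Hodge norms to periods, fix $t\in\cL$ and write $Q=Q_t$. Let $C\geq1$ be
a moderate bound for the norms of the first two derivatives of $Q$ on the ball of
radius $2$ in $\C^{n+1}$. Put
$$
 g:=\min\{|\nabla Q(z)|\;:\;|z|=1,\ Q(z)=0\}.
$$

\begin{lemma}\label{lem:grad}
The quantity $1/g$ is moderate.
\end{lemma}

\begin{proof}
Let $|z|=1$, $Q(z)=0$ and $\eta:=(2n)^{-D}/C$. Suppose first that $|z_0|\leq\eta$. Then
$|z_i|\geq1/(2n)$ for some $i\geq1$. On the hyperplane $x_0=0$ we have
$\partial_iQ=Dx_i^{D-1}$, so
$$
 |\partial_iQ(z)|\geq D(2n)^{1-D}-C\eta\geq(2n)^{-D}.
$$
Suppose now that $|z_0|>\eta$. Then $x=(z_1,\ldots,z_n)/z_0$ is a moderate point of
$V_t$, and $\chi(t)=\sum_{i\geq1}a_i(t,x)\partial_iF_t(x)$. As the $a_i(t,x)$ and
$1/\chi(t)$ are moderate, so is $1/|\nabla F_t(x)|$. We conclude with
$\partial_iQ(z)=z_0^{D-1}\partial_iF_t(x)$.
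\end{proof}

\begin{lemma}\label{lem:tube}
Let $k\leq N^{\Oh(1)}$, and let $A\in\C[x]$ have degree at most $kD-n-1$ and a moderate
sum of moduli of coefficients. For each class $\gamma$ of the transported basis,
$\int_{\tub\gamma}A\,dx/F_t^k$ is moderate.
\end{lemma}

\begin{proof}
By the assumption on the degree, the form extends holomorphically to
$\proj^n\setminus W_t$. It equals $\tilde A\,\Omega/Q^k$, where $\tilde A$ is the
homogenization of $A$ to degree $kD-n-1$ and
$\Omega_z(v_1,\ldots,v_n)=\det(z,v_1,\ldots,v_n)$.

For a zero $z$ of $Q$ on the unit sphere, let
$\nu(z):=\overline{\nabla Q(z)}/|\nabla Q(z)|$. This vector is orthogonal to $z$ and
spans the normal line to $W_t$. Put $\epsilon:=g/(2C)\leq1/2$. Taylor's formula gives
\begin{equation}\label{eq:tube}
  |Q(z+v\nu(z))|\geq|v|\,g/2\qquad\text{for }v\in\C,\ |v|\leq\epsilon .
\end{equation}
Consider the map $(z,v)\mapsto[z+v\nu(z)]$ from the normal disc bundle of $W_t$ of radius
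$\epsilon$ to $\proj^n$. For small $|v|$ it parametrizes a tubular neighborhood, and
by~\eqref{eq:tube} it meets $W_t$ only for $v=0$. So the image of the circle bundle
$|v|=\epsilon$ over $\gamma$ is homologous to $\tub\gamma$ in $\proj^n\setminus W_t$.
Pulling the form back and integrating along the circles, we obtain a smooth closed
$(n-1)$-form $\omega$ on $W_t$ with $\int_\gamma\omega=\int_{\tub\gamma}A\,dx/F_t^k$.

To estimate $\omega$ at a point, use a local lift of $W_t$ to the unit sphere that is
horizontal, hence isometric, at this point. The derivative of $\nu$ has norm at most
$C/g$. So $z+v\nu(z)$, and its derivatives along unit tangent vectors to $W_t$ or to the
circle, all have norm at most $2$. On the circle $|Q|\geq\epsilon g/2$. With
Lemma~\ref{lem:grad}, this shows that the pointwise norm of $\omega$ is moderate.

Finally, let $\eta$ be the harmonic form dual to $\gamma$. Then
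$$
 \Big|\int_\gamma\omega\Big|=\Big|\int_{W_t}\omega\wedge\eta\Big|
 \leq\sup|\omega|\;(\vol W_t)^{1/2}\,\|\gamma\|_t .
$$
Since $\vol W_t=D\pi^{n-1}/(n-1)!$, Lemma~\ref{lem:hodge} finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

{\em The bound for $Y$.} The forms $x^\alpha dx/F_t$ may have poles at infinity, so
Lemma~\ref{lem:tube} does not apply to them. It does apply to a high derivative. Put
$k:=nDN$ and write $\partial_t^k(x^\alpha/F)=A_k/F^{k+1}$. The left-hand side is a
combination of terms
$$
 \frac{x^\alpha\,\partial_t^{k_1}F\cdots\partial_t^{k_l}F}{F^{l+1}},
 \qquad k_1+\cdots+k_l=k,\quad1\leq k_i\leq N .
$$
Here $l\geq nD$, and each $\partial_t^{k_i}F$ has degree less than $D$ in $x$. So each
term has degree at most $|\alpha|-D-l\leq-n-1$ in $x$, and
$\deg_xA_k\leq(k+1)D-n-1$. The recurrence
$A_{j+1}=F\partial_tA_j-(j+1)A_j\partial_tF$ shows that $A_k$ has degree $N^{\Oh(1)}$ in
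$t$, and that the moduli of its coefficients add up to at most $2^{N^{\Oh(1)}}$. By
Lemma~\ref{lem:tube}, the derivative $P^{(k)}$ is moderate on $\cL$.

Differentiating~\eqref{eq:GM} gives $P^{(j)}=\chi^{-j}M_jP$, with $M_0=\mathrm{Id}$ and
$M_{j+1}=\chi M_j'-j\chi'M_j+M_jM$. Since $\chi(0)$ is a nonzero integer,
Lemma~\ref{lem:start} gives $\|P^{(j)}(0)\|\leq2^{N^{\Oh(1)}}$ for $j<k$. Therefore
$$
 P(t_*)=\sum_{j<k}P^{(j)}(0)\frac{t_*^j}{j!}
 +\int_{\cL}\frac{(t_*-t)^{k-1}}{(k-1)!}\,P^{(k)}(t)\,dt
$$
is moderate, and so is $Y(t_*)$.
\medskip

{\em The bound for $Y^{-1}$.} Continuation along a loop multiplies $P$ by a matrix in
$GL_\mu(\Z)$. Hence $f:=(\det Y)^2$ is a single-valued holomorphic function on
$\C\setminus Z$, with no zeros and with $f(0)=1$.

Fix $z\in Z$ and a closed disc centered at $z$ on which $\rho(t)=|t-z|$. Some admissible
sequence ends on its boundary. From there any $t\neq z$ in the disc is reached, going
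first along the circle and then along a radius, in $\Oh(\log(1/|t-z|))$ further steps as
$t\to z$. The bound for $Y$ holds for every admissible sequence. It shows that
$|f(t)|\,|t-z|^{B}$ is bounded near $z$, for some $B=N^{\Oh(1)}$ independent of $z$. For
large $|t|$ we have $\rho(t)\geq|t|/2$, and the same argument shows that
$|f(t)|\,|t|^{-B}$ is bounded near infinity. Consequently
$$
 f(t)=\prod_{z\in Z}(1-t/z)^{m_z},\qquad m_z\in\Z,\quad m_z\geq-B,\quad\sum_zm_z\leq B .
$$
This forces $|m_z|\leq B|Z|=N^{\Oh(1)}$. Each factor $1-t_*/z$ is moderate and has a
moderate inverse. So $1/\det Y(t_*)$ is moderate and, by Cramer's rule, so is
$Y(t_*)^{-1}$.\qed

\section{Proof of Theorem~A}\label{sec:A}

Replacing $S$ by $S\times(0,1)$ or $S\times(0,1)^2$, we may assume that $n\geq3$ is odd.
We may also assume that the polynomials $g_1,\ldots,g_s$ in the formula are nonzero. We set
$D:=2sd+4$. From now on $N$ denotes a number of the form $\tau^{\Oh(1)}(sd)^{\Oh(n)}$,
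which will bound the sizes of all the families we use.

\subsection{Reduction to single inequalities}

\begin{proposition}\label{prop:red}
At cost $N^{\Oh(1)}$ one can compute a finite set $\cJ$, rational numbers $c_J$, and
families $F^J$ of size at most $N$, for $J\in\cJ$, such that
$$
  \vol S=\lim_{t\to+\infty}\sum_{J\in\cJ}c_J\vol\{F^J_t<0\}.
$$
\end{proposition}

\begin{proof}
Put $a:=d(n+1)$ and $b:=(n+1)D+2d(s+1)n^2$, and define
$$
 h_0:=|x|^2-t,\qquad h_j:=|x|^{2d}+t^ag_j\quad(1\leq j\leq s).
$$
For $J\subseteq\{0,\ldots,s\}$ let $h_J:=\prod_{j\in J}h_j$ and $F^J:=E+t^bh_J$. This is a
family, because $\deg_xh_J\leq2sd+2<D$.

{\em The coefficients.} Regard $t$ and $t^a$ as two independent real variables. Let
$\Sigma\subseteq\{\pm1\}^{s+1}$ be the set of sign vectors without zeros taken by
$(h_0,\ldots,h_s)$ on $\R^{n+2}$. It has $(sd)^{\Oh(n)}$ elements and can be computed at
cost $N^{\Oh(1)}$~\cite[Ch.~13]{BPR}. It contains $\mathbf 1=(1,\ldots,1)$. For
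$\sigma\in\Sigma$ let $\psi(\sigma):=1$ if $\sigma_0=-1$ and the formula defining $S$ is
true when the $g_j$ have the signs $\sigma_j$. Otherwise let $\psi(\sigma):=0$.

The functions $\sigma_J:=\prod_{j\in J}\sigma_j$ span $\Q^\Sigma$. We find a basis
$(\sigma_J)_{J\in\cJ}$ as follows. Start with the constant function $1$. For
$j=0,\ldots,s$, adjoin the products of the current functions by $\sigma_j$ and keep a
maximal independent subset. Solving a linear system then gives
$\psi=-\frac12\sum_{J\in\cJ}c_J\sigma_J$. Since $\psi(\mathbf 1)=0$, we have
$\sum_Jc_J=0$, and so $\psi=\sum_Jc_J(1-\sigma_J)/2$.

Let $S_t$ be the set of $x$ with $|x|^2<t$ that satisfy the formula with $h_j(t,\cdot)$ in
place of $g_j$. The sets $\{h_J(t,\cdot)<0\}$ are bounded, and integrating the last
identity gives
\begin{equation}\label{eq:comb}
  \vol S_t=\sum_{J\in\cJ}c_J\vol\{h_J(t,\cdot)<0\}.
\end{equation}

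{\em The limit.} In this paragraph and the next, $t\to+\infty$ and constants may depend on
the input. If a polynomial $h$ is monic of degree $e\geq1$ in $x_1$, then factoring it on
each line parallel to the first axis shows that
\begin{equation}\label{eq:sub}
 \vol\{x:|x|\leq\lambda,\ |h(x)|\leq\varepsilon\}\leq2e\,\varepsilon^{1/e}(2\lambda)^{n-1}.
\end{equation}
After a rotation, every nonconstant $g_j$ is a constant multiple of such a polynomial, with
$e\leq d$. On the ball $|x|^2<t$, the signs of $h_j$ and $g_j$ agree unless
$|g_j|\leq t^{d-a}=t^{-dn}$. By~\eqref{eq:sub} the exceptional set has volume
$\Oh(t^{-n}t^{(n-1)/2})$. Hence $\vol S_t\to\vol S$.

All the $h_j$ are positive outside a ball of radius $\Oh(t^{n+1})$, and on this ball
$E=\Oh(t^{(n+1)D})$. The set $\{F^J_t<0\}$ is contained in $\{h_J<0\}$. A point of the
difference lies in the ball and satisfies $|h_J|\leq t^{-b}E=\Oh(t^{-2d(s+1)n^2})$. At such a
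point some factor satisfies $|h_j|=\Oh(t^{-2dn^2})$. Each $h_j$ is monic in $x_1$ of degree at
most $2d$. By~\eqref{eq:sub} the difference has volume
$\Oh(t^{-n^2}t^{(n+1)(n-1)})=\Oh(1/t)$. With~\eqref{eq:comb}, this proves the statement.
\end{proof}

\subsection{Computing the limit}

Evaluating the sum at a value of $t$ with $p$ or more bits would not give a cost almost linear
in $p$. We use instead a value independent of $p$, and recover the limit by turning around
infinity.

Let $T$ be a small positive integer such that the set $Z$ of every family $F^J$ lies in the
disc $|t|\leq T/2$. By~\eqref{eq:vol}, the function
$$
  \varphi_J(z):=\vol\{F^J_{Te^z}<0\},\qquad z\geq0,
$$
extends holomorphically to the half-plane $\Re z>-\log2$. Put $m:=2\mu^3$, and let $\Phi_J$ be
the $m$-fold primitive of $\varphi_J$ that vanishes to order at least $m$ at $0$. Define
integers $\Pi_l$ by
$$
  \Pi(X)=\sum_l\Pi_lX^l:=\prod_{k=1}^{2\mu^2}(X^k-1)^\mu .
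$$

\begin{proposition}\label{prop:lim}
We have
\begin{equation}\label{eq:final}
 \vol S=\frac1{(2\pi i)^m\,\big((2\mu^2)!\big)^\mu}
 \sum_{J\in\cJ}\sum_lc_J\,\Pi_l\,\Phi_J(2\pi il).
\end{equation}
\end{proposition}

\begin{proof}
For each family, the monodromy along the circle $|t|=T$ has roots of unity as its eigenvalues
on $H_{n-1}(W_t;\Q)$, by the monodromy theorem~\cite[Lemma~4.5]{Schmid}. The kernel of
$H_{n-1}(V_t)\to H_{n-1}(W_t)$ consists of tubes over classes of $W^\infty$, and the monodromy
fixes these. So the eigenvalues on $H_{n-1}(V_t;\Z)\simeq\Z^\mu$ are roots of unity too. A
primitive $k$th root of unity has degree at least $\sqrt{k/2}$. The characteristic polynomial
of the monodromy therefore divides $\Pi$.

Let $\mathsf{S}$ be the shift $z\mapsto z+2\pi i$ acting on functions, and put
$\varphi:=\sum_Jc_J\varphi_J$ and $\Phi:=\sum_Jc_J\Phi_J$. We have shown that
$\Pi(\mathsf S)\varphi=0$. Hence $\varphi$ is a polynomial in $z$ whose coefficients have period
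$2\pi i\ell$, for some integer $\ell\geq1$. By Theorem~\ref{thm:main}, $\varphi$ grows at most
exponentially in each horizontal half-strip, since reaching $Te^z$ takes $\Oh(|z|)$ steps for
large $|z|$. It follows that
$$
  \varphi(z)=\sum_jz^jf_j(e^{-z/\ell}),
$$
where the sum is finite and the $f_j$ are meromorphic at $0$. By Proposition~\ref{prop:red},
$\varphi(z)$ tends to the finite number $\vol S$ as $z\to+\infty$ on the real axis. Looking at
the dominant term, we see that $f_0$ is holomorphic at $0$ and that the other $f_j$ vanish there.
So $\varphi\to\vol S$ uniformly in every horizontal half-strip.

Now let $\Psi:=\Pi(\mathsf S)\Phi$. Its $m$th derivative is $\Pi(\mathsf S)\varphi=0$, so $\Psi$
is a polynomial. On the other hand, $(\mathsf S^k-1)f=I_kf'$, where $I_kf(z)$ is the integral of
$f$ from $z$ to $z+2\pi ik$. As $\Pi$ has $m$ factors, $\Psi=\prod_kI_k^\mu\varphi$. Therefore
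$$
  \lim_{z\to+\infty}\Psi(z)=\vol S\;\prod_{k=1}^{2\mu^2}(2\pi ik)^\mu .
$$
A polynomial with a finite limit is constant. So this limit equals $\Psi(0)$, which is the double
sum in~\eqref{eq:final}.
\end{proof}

\subsection{The algorithm}

For the family $F^J$, enlarge~\eqref{eq:GM} by $m$ further unknowns:
\begin{equation}\label{eq:aug}
 \chi y'=My,\qquad tv_1'=\sum_\alpha r_\alpha y_\alpha,\qquad
 tv_{k+1}'=v_k\quad(1\leq k<m).
\end{equation}
Start at $t=T$ with $y=w(T)$ and $v_1=\cdots=v_m=0$. By~\eqref{eq:vol}, the solution satisfies
$v_m(Te^z)=\Phi_J(z)$. So $\Phi_J(2\pi il)$ is the value of $v_m$ after $l$ counterclockwise
turns around the square with vertices $T(\pm1\pm i)$. This gives the following algorithm.

\begin{center}
\begin{minipage}{4.6in}
\begin{tabbing}
nn\=nn\=nn\=\kill
\>Algorithm {\sf Vol}\\[2pt]
\>{\bf input} a formula for $S$, and $p$\\[2pt]
\>\>compute $\cJ$, the $c_J$, the $F^J$, their systems~\eqref{eq:aug}, and $T$\\[2pt]
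\>\>{\tt for} $J\in\cJ$\\[2pt]
\>\>\>continue $y^0$ from $0$ to $1$ for the family $(1-t)E+tF^J_T$\\[2pt]
\>\>\>$w:=\frac1\pi\Im y(1)$\\[2pt]
\>\>\>continue $(w,0,\ldots,0)$ along $\deg\Pi$ turns of the square\\[2pt]
\>\>\>record $\Phi_J(2\pi il)$ after $l$ turns, for each $l$\\[2pt]
\>\>{\tt return} the real part of the right-hand side of~\eqref{eq:final}
\end{tabbing}
\end{minipage}
\end{center}

The point $T$ is regular for $F^J$, so $1$ is regular for the linear family in the first
continuation. We perform this continuation along the sequence of Lemma~\ref{lem:steps}. By
Proposition~\ref{prop:hom}, the vector $w$ is the period vector $w(T)$ of $F^J$. By
Proposition~\ref{prop:lim}, the algorithm would return $\vol S$ if its arithmetic were exact.

We now bound the cost. The first instruction costs $N^{\Oh(1)}$, by Propositions~\ref{prop:ode}
and~\ref{prop:red}. By Corollary~\ref{cor:main} and \S\ref{sec:facts}, the vector $w$ has norm at
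most $2^{N^{\Oh(1)}}$ and can be computed within $2^{-p}$ at cost $N^{\Oh(1)}p\log^3p$.

For the second continuation, divide the square into $64$ steps of length $T/8$. On the square
$\rho\geq T/2$. So these steps extend the admissible sequence from $0$ to $T$ which
Lemma~\ref{lem:steps} provides for $F^J$. By Corollary~\ref{cor:main}, the local solutions
of~\eqref{eq:GM} for these steps are bounded by $2^{N^{\Oh(1)}}$. The other entries of the local
solutions of~\eqref{eq:aug} are iterated integrals, with respect to $dt/t$, of $1$ and of
$\sum_\alpha r_\alpha y_\alpha$. Along any radius of one of the discs $B_j$ we have
$\int|dt/t|\leq1/3$, so these entries obey a bound of the same form. The local solutions are the
same at every turn, and $\deg\Pi=N^{\Oh(1)}$. Thus Proposition~\ref{prop:cont} applies with
$\Lambda=N^{\Oh(1)}$.

Finally, the sum in~\eqref{eq:final} has $N^{\Oh(1)}$ terms. All the numbers $c_J$ and $\Pi_l$, the
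vectors $w$ and the transition matrices are bounded by $2^{N^{\Oh(1)}}$. It is therefore enough to
compute each of them, and $\pi$, with $p+N^{\Oh(1)}$ correct bits after the binary point. The total
cost is
$$
  N^{\Oh(1)}p\log^3p=\tau^{\Oh(1)}(sd)^{\Oh(n)}\,p\log^3p .
$$
This proves Theorem~A.\qed

\section{Proof of Theorem~B}\label{sec:B}

Consider the two sets
$$
  S_\pm:=\{(x,y)\in S\times\R\mid 0<yB(x)^2<\pm A(x)B(x)\}.
$$
By Fubini's theorem, their volumes are the integrals on $S$ of the positive and negative parts of
$A/B$. Both are finite, and
$$
  \int_S\frac AB\,dx=\vol S_+-\vol S_- .
$$
Each set is defined in $\R^{n+1}$ by $s+2$ polynomials of degree at most $2d+1$ and bit size
$\Oh(\tau+n\log d)$. Two applications of Theorem~A, with $p+1$ in place of $p$, give the result.\qed

\end{document}
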